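\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
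\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}

\title{The center of the reduced enveloping algebras of $\mathfrak{gl}_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dimension of the center of the reduced enveloping algebra $U_\chi(\mathfrak{gl}_n)$ for every $p$-character $\chi$ and every prime $p$. It is a product of Fuss--Catalan numbers $\frac1{m+1}\binom{(m+1)p}{m}$, with one factor for each column of the Jordan type of $\chi$. In particular it is constant along sheets. The center of each block is identified with the dual of a fiber of a coherent sheaf on the commuting variety. These fibers are computed with parity sheaves on the affine Grassmannian and a straightening law for affine permutations.
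\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main results}
This paper describes the centers of the reduced enveloping algebras of $\mathfrak{gl}_n$ in terms of commuting matrices, and computes their dimensions. There is no restriction on the characteristic or on the $p$-character.

Let $\kk$ be an algebraically closed field of characteristic $p>0$. Let $G=GL_n$, with Lie algebra $\g$ and enveloping algebra $U$. For $\chi\in\g^*$, let $U_\chi$ be the quotient of $U$ by the elements $\xi^p-\xi^{[p]}-\chi(\xi)^p$ with $\xi\in\g$. We view $\chi$ as a matrix by means of the trace form. If $\chi$ is nilpotent, the Harish-Chandra center splits $U_\chi$ into blocks $U_\chi^\mu$. Here $\mu=(\mu_0,\dots,\mu_{p-1})$, and $\mu_j$ is the number of coordinates equal to $j$ in a $\rho$-shifted highest weight in $\mathbb F_p^n$.

Under mild assumptions on $p$, Mirkovi\'c and Rumynin \cite{MR} computed the center $Z(U_\chi)$ for regular $\chi$, where it is a quotient of the center of $U$. Topley \cite{To} showed that it is such a quotient for no other $\chi$. For $\chi=0$, Tange \cite{Ta} determined the part of degree $\leqslant n$. The analogous problem for the small quantum group is the subject of conjectures of Lachowska and Qi \cite{LQ}. Bezrukavnikov, Boixeda Alvarez, Shan and Vasserot \cite{BBSV} used affine Springer fibers to prove that the conjectured dimension is a lower bound, and announced counterparts of their constructions in characteristic $p$. We know of no earlier formula, even a conjectural one, for general $\chi$.

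The geometric objects are the following. Let $T$ be the diagonal torus, $\ft$ its Lie algebra and $W=S_n$. Let $\cC\subset\g\times\g$ be the scheme of commuting pairs $(X,Y)$. Conjugation gives a dominant map $G/T\times\ft^2\to\cC$. Let $\cR$ be the integral closure of $\kk[\cC_{\rm red}]$ in the function field of $G/T\times\ft^2$. Its spectrum is the normalized isospectral commuting variety, studied over $\mathbb C$ by Ginzburg \cite{Gi}. Let $W_\mu\subset W$ be the Young subgroup of type $\mu$ and set $\cR_\mu=\cR^{W_\mu}$. For $e\in\g$, let $\cF_\mu(e)$ be the fiber of the $\kk[\cC]$-module $\cR_\mu$ at the point $(e,0)$.

\begin{thmA}
Let $\chi$ be nilpotent, and let $e$ be a nilpotent matrix of the same Jordan type. There is an isomorphism of vector spaces
$$Z(U_\chi^\mu)^*\simeq\cF_\mu(e).$$
Moreover, the centralizer of $\chi$ in $G$ acts trivially on $Z(U_\chi)$.
\end{thmA}

The \emph{column lengths} of a matrix $\chi$ are the nonzero numbers, with multiplicities, among
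$$\dim\ker(\chi-z)^j-\dim\ker(\chi-z)^{j-1},\qquad z\in\kk,\quad j\geqslant1.$$
For $\ell\geqslant2$ we set
$$P_m(t_0,\dots,t_{\ell-1})=\frac1{m+1}\sum_{\nu_0+\dots+\nu_{\ell-1}=m}\ \prod_j\binom{m+1}{\nu_j}t_j^{\nu_j}.$$

\begin{thmB}
Let $\chi$ be nilpotent, with column lengths $m_1,\dots,m_s$. Then $\dim Z(U^\mu_\chi)$ is the coefficient of $t^\mu$ in $\prod_{i}P_{m_i}(t_0,\dots,t_{p-1})$.
\end{thmB}

\begin{thmC}
Let $p$ be any prime, and let $\chi\in\mathfrak{gl}_n^*$ be any $p$-character, with column lengths $m_1,\dots,m_s$. Then
$$\dim Z(U_\chi)=\prod_{i=1}^s\frac1{m_i+1}\binom{(m_i+1)p}{m_i}.$$
\end{thmC}

The matrices with given column lengths form a sheet of $\g$. So the centers form a flat family over each sheet. For regular $\chi$ the formula gives $p^n$. For $\chi=0$ and $p=2$ it gives the Catalan number $C_{n+1}$. If $p\nmid n$, the center of the restricted enveloping algebra of $\mathfrak{sl}_n$ has dimension $\frac1{(n+1)p}\binom{(n+1)p}{n}$. This is the number found in \cite[Theorem C]{BBSV} on the side of affine Springer fibers.

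\subsection{Ingredients of proofs}
We first show that $\cR_\mu$ is generated over $\kk[\cC]$ by its $G$-invariants. This is a counterpart for commuting matrices of Haiman's polygraph theorem \cite{H1}. To prove it we realize the covariants of $\cR_\mu$ as traces of cyclic chains of morphisms between parity sheaves. Spanning sets for such traces are obtained cell by cell, as in the work of Elias and Lauda \cite{EL}.

The main step is an upper bound for $\dim\cF_\mu(e)$. This fiber is a quotient of a module with a triangular basis indexed by affine permutations. That module is an algebraic form of the equivariant homology of the affine Springer fibers of \cite{GKM,BBSV}. For $e=0$ our argument is a version of the alcove count in \cite[\S2.3]{BBSV}, and it leads to parking functions, as in \cite{CO}. For $e\neq0$ that count is too large, and we add Garnir relations with polynomial coefficients. They were suggested by the iterated Grassmannian bundles in \cite{DLP}. The lower bound follows by semicontinuity from Haiman's theorem on complex diagonal coinvariants \cite{H2}. Diagonal coinvariants over $\kk$ would give the wrong answer: for $n=p=2$ they have dimension $4$, while $\dim\cF_{(1,1)}(0)=3$.

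Finally, the center of $U_\chi$ is dual to $U_\chi/[U_\chi,U_\chi]$. We deform this space by varying $\chi$ and by twisting the commutators with an element of $G$. As in \cite{BCHN}, this produces a sheaf on the commuting scheme. We prove that it has no torsion, and we identify it with $\bigoplus_\mu\cR_\mu$ by taking traces on baby Verma modules.

\subsection{Perspectives}
Our results describe $Z(U_\chi)$ as a vector space. They do not give a presentation of the ring. The proofs rely on minuscule coweights, and we make no claim outside type $A$.

\subsection{Notation}
The case $n=1$ is trivial, so we assume $n\geqslant2$. Let $V=\kk^n$, with basis $v_1,\dots,v_n$. Let $B$ be the upper triangular Borel subgroup, with Lie algebra $\fb=\ft\oplus\fn$. Let $x_i,y_i$ be the coordinates on $\ft^2$. Set $S=\kk[x]$, with fraction field $K$, and $\Delta=\prod_{i<j}(x_i-x_j)$. Let $\delta$ be the discriminant of the characteristic polynomial of $X$. A superscript $\circ$ means that $\det Y=y_1\cdots y_n$ is inverted. We write $\one_Q\in\Z^n$ for the indicator vector of $Q\subset[1,n]$.

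In \S\S\ref{s:gr}--\ref{s:fib} the characteristic of $\kk$ may also be zero, and $\mu=(\mu_0,\dots,\mu_{\ell-1})$ is any sequence of $\ell\geqslant2$ nonnegative integers with sum $n$. It cuts $[1,n]$ into consecutive intervals $J_0,\dots,J_{\ell-1}$. We drop the index $\mu$ when $W_\mu$ is trivial.

\section{Commuting matrices and the affine Grassmannian}\label{s:gr}

\subsection{Covariants}
The scheme $\cC$ is irreducible of dimension $n^2+n$ \cite{MT}, and it is smooth at the pairs where $X$ is regular. The inclusion $\cR\subset\kk[G/T\times\ft^2]$ becomes an equality after inverting $\delta$.

For a finite dimensional $G$-module $M$ we set $\cP_\mu(M)=(\cR_\mu\otimes M)^G$. We view $\cP(M)$ as a submodule of $\kk[x,y]\otimes M^T$, by restriction to the base point of $G/T$. Then $\cP_\mu(M)=\cP(M)^{W_\mu}$, where $W$ acts on $M^T$ by permutation matrices. The divisor $\delta=0$ is stable under the translations $Y\mapsto Y+c$, so the locus $\delta=\det Y=0$ has codimension two. Since $\cR$ is normal, we get
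\begin{equation}\label{hartogs}
\cP(M)=\cP(M)^\circ\cap(\kk[x,y]\otimes M^T).
\end{equation}
Let $E_{ij}$ be the matrix units, with divided powers $E_{ij}^{(r)}$. Every $F\in\cP(M)$ satisfies
\begin{equation}\label{rank1}
E_{ij}^{(r)}F\in(x_i-x_j,\,y_i-y_j)^r\otimes M,\qquad i\neq j,\quad r\geqslant0.
\end{equation}
Indeed, consider the smooth variety of tuples $(x,y,z,s)$ with $y_i-y_j=z(x_i-x_j)$. It maps to $\cC$ by $(x+sE_{ij},\,y+szE_{ij})$. Generically this pair is the conjugate of $(x,y)$ by $1-s(x_i-x_j)^{-1}E_{ij}$. The pull-back of $F$ is integral, hence regular. So $(x_i-x_j)^r$ divides $E^{(r)}_{ij}F$ on this variety, and this is \eqref{rank1}.

Let $\epsilon=(\epsilon_1,\dots,\epsilon_m)$ be a sequence of signs with sum zero. Set $V^\epsilon=V^{\epsilon_1}\otimes\dots\otimes V^{\epsilon_m}$, where $V^{1}=V$ and $V^{-1}=V^*$. Let $X_t,Y_t$ be the operators $X,Y$, or their transposes, acting on the $t$-th factor. They multiply the component of index $(i_1,\dots,i_m)$ by $x_{i_t}$ and $y_{i_t}$. Each matching of the factors $V$ with the factors $V^*$ defines an element of $V^\epsilon$, which is a product of identity tensors. Let $\cD_\mu(\epsilon)$ be the module generated by these elements over $\kk[x,y]^{W_\mu}$ and the $X_t,Y_t$.

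\begin{theorem}\label{t:fft}
We have $\cP_\mu(V^\epsilon)=\cD_\mu(\epsilon)$.
\end{theorem}

The proof is given in \S\ref{ss:proof}. Set
$$\cN=\cP_\mu(V^{\otimes n}\otimes{\det}^{-1}),\qquad\Omega=\sum_{u\in S_n}\sgn(u)\,v_{u(1)}\otimes\dots\otimes v_{u(n)}\in\cN.$$

\begin{corollary}\label{c:gen}
{\rm(a)} The $\kk[\cC]$-module $\cR_\mu$ is generated by $\kk[x,y]^{W_\mu}$.

{\rm(b)} The module $\cN$ is generated by $\Omega$ over $\kk[x,y]^{W_\mu}$ and the $X_t,Y_t$.
\end{corollary}

\begin{proof}
Every element of $\cR_\mu$ is a component of a covariant with values in a module $M$ on which the center of $G$ acts trivially. For (a) it is enough to embed $M$ in a sum of modules $V^\epsilon$. This is clear in characteristic zero. In characteristic $p$, the module $M$ embeds in $M\otimes\mathrm{St}_r\otimes\mathrm{St}_r^*$, where $\mathrm{St}_r$ is the $r$-th Steinberg module. This is a tilting module for $r\gg0$. Indecomposable tilting modules are summands of tensor products of exterior powers of $V$ and $V^*$, see \cite[II.E]{J1}, and exterior powers embed in tensor powers.

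For (b), embed $\det^{-1}$ in $(V^*)^{\otimes n}$ and apply the theorem to $F\in\cN$. Consider the components whose index is the same permutation $u$ in both halves. Only the identity matching contributes to them. So $F=g\Omega$, where $g$ is the coefficient of this matching.
\end{proof}

\begin{lemma}\label{l:codim1}
We have $\cP(V^\epsilon)_{\mathfrak p}=\cD(\epsilon)_{\mathfrak p}$ for each prime $\mathfrak p\subset S$ of height one.
\end{lemma}

\begin{proof}
We may assume that $\mathfrak p$ contains no root other than $\pm(x_1-x_2)$. The projections of $V$ onto $V'=\kk v_1\oplus\kk v_2$ and onto the lines $\kk v_i$, $i>2$, are polynomials in $X$ over $S_{\mathfrak p}$. So it is enough to treat an element $F$ of weight zero in a mixed tensor power of $V'$, with coefficients in $\kk[x,y]$, which satisfies \eqref{rank1} for $(i,j)=(1,2)$.

Let $r$ be maximal with $E_{12}^{(r)}F\neq0$. This is a highest weight vector of weight $(r,-r)$ for $GL_2$. Such vectors are spanned by products of identity tensors and $r$ copies of $E_{12}$, as shown by the Temperley--Lieb basis, which is defined over $\Z$. In such a product, replace each $E_{12}$ by
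$$X-x_1=(x_2-x_1)E_{22}\qquad\text{or}\qquad Y-y_1=(y_2-y_1)E_{22}.$$
We get elements of $\cD(\epsilon)_{\mathfrak p}$ which satisfy \eqref{rank1} for $(1,2)$ and are killed by $E_{12}^{(r')}$ for $r'>r$. By \eqref{rank1}, some $\kk[x,y]$-combination of them has the same image as $F$ under $E_{12}^{(r)}$. We subtract it and use induction on $r$.
\end{proof}

\subsection{Parity sheaves}\label{ss:par}
Let $\Gr$ be the ind-variety of lattices in $\mathbb C((\varpi))^n$. Label the product of $\varpi^{-h-1}$ and the $i$-th basis vector by the integer $nh+i$. For $\ba\in\Z^n$ set $\theta_i(\ba)=na_i+i$. Let $L_\ba$ be the lattice spanned by the labels $\theta_i(\ba)-nh$ with $i\in[1,n]$ and $h>0$. Let $\Gr^+$ be the closed set of lattices containing $L_0$.

Let $\cI$ be the Iwahori subgroup which preserves the span of the labels $\leqslant c$ for every $c$. Let $\cI_\mu\supset\cI$ be the parahoric subgroup of $GL_n(\mathbb C[[\varpi]])$ with Weyl group $W_\mu$. We call $\ba$ \emph{sorted} if it is weakly increasing on each $J_j$. The $\cI_\mu$-orbits in $\Gr$ are the $O_\ba=\cI_\mu L_\ba$ with $\ba$ sorted, and $\cI L_\ba$ is then open in $O_\ba$. We order $\Z^n$ by the closure relations of $\cI$-orbits.

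An \emph{even complex} is an $\cI_\mu$-equivariant bounded constructible complex of $\kk$-sheaves whose stalks and costalks lie in even degrees. We allow morphisms of all degrees. On $\Gr$, and on the other partial affine flag varieties of $GL_n$, the following holds in every characteristic \cite[\S\S2.1, 2.2, 4.1]{JMW}.
\begin{itemize}
\item[(P1)] Up to shift, there is one indecomposable even complex for each orbit. It is supported on the closure and extends the constant sheaf. For the orbit $O_\ba$ we denote it by $\cE_\ba$. Inverse and direct images under the projections between partial flag varieties preserve even complexes.
\item[(P2)] Restriction to an open union of orbits is surjective on morphisms of even complexes.
\item[(P3)] A morphism of even complexes which vanishes on such an open set factors through an even complex supported on the complement.
\end{itemize}
Property (P3) follows from the other two. Add to the open set an orbit which is open in the complement. On the union, the morphism factors through a sum of shifted constant sheaves on this orbit. Extend both factors by (P2), subtract, and repeat.

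\subsubsection*{Hecke functors}
For $1\leqslant c\leqslant n$, let $\cY_c$ be the variety of pairs $(L,L')$ such that $L\subset L'\subset\varpi^{-1}L$ and $\dim L'/L=c$. Let $\cY_{-c}$ be the transposed correspondence. Let $\pi_1,\pi_2$ be the projections and set $\Theta_{c}=\pi_{1*}\pi_2^*$, for $c$ of either sign.

Identify $S$ with the torus equivariant cohomology of a point. For an even complex $P$, let $P_\ba$ be the torus equivariant cohomology of its stalk at $L_\ba$, tensored with $K$. By restriction to fixed points, a morphism $f:P\to\Theta_{\pm c}P'$ has components
$$f(\ba,\bb):P_\ba\to P'_\bb,\qquad\bb=\ba\pm\one_Q,\quad|Q|=c.$$
For $\Theta_{-1}$ and $Q=\{i\}$, we normalize the component by dividing it by $\prod_{j\neq i}(x_i-x_j)$. In this way $\Theta_{\pm1}$ becomes the tensor product with $V^{\pm1}$. The localization formula gives the components of the following natural transformations. The signs do not depend on the indices.
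\begin{itemize}
\item[(N1)] The first Chern class of the tautological line bundle on $\cY_{\pm1}$ acts by $\pm x_i$.
\item[(N2)] The functors $\Theta_1$ and $\Theta_{-1}$ are biadjoint up to shift. The units are Gysin maps from the diagonal and the counits are integrations over it. With our normalization they become, up to sign, the coevaluations and evaluations for $V$ and $V^*$.
\item[(N3)] The complete flags refining a pair in $\cY_{\pm c}$ form a closed subvariety of the $c$-fold convolution of $\cY_{\pm1}$. Pull-back followed by the Gysin map gives $\Theta_{\pm c}\to\Theta_{\pm1}^c$. Before normalization its components are $\pm\prod_{s<t}(x_{i_s}-x_{i_t})$.
\item[(N4)] For $c=2$, restriction and integration give a map $\Theta_1^2\to\Theta_2$, with components $\pm(x_{i_1}-x_{i_2})^{-1}$ for $i_1\neq i_2$. Its composite with (N3) becomes $\pm(1-\text{flip})$ on $V\otimes V$. So the flip of $V\otimes V$ comes from a natural transformation. By (N2), so do the flips involving $V^*$.
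\end{itemize}

\begin{lemma}\label{l:edge}
Let $\ba,\bb$ be sorted, and set $O=\cY_c\cap(O_\ba\times O_\bb)$.

{\rm(a)} There is a surjection $\Hom(\cE_\ba,\Theta_c\cE_\bb)\to H^\bullet_{\cI_\mu}(O)$. Its kernel is spanned by composites $\cE_\ba\to P\to\Theta_c\cE_\bb$ and $\cE_\ba\to\Theta_cP'\to\Theta_c\cE_\bb$, where $P$ and $P'$ are even complexes supported on the boundaries of $O_\ba$ and $O_\bb$, and the last arrow comes from a map $P'\to\cE_\bb$.

{\rm(b)} Let $(L_\ba,L_\bb)\in\cY_c$. Then $H^\bullet_{\cI_\mu}(O)$ is the ring of invariants in $S$ of the stabilizer of $(\ba,\bb)$ in $W_\mu$. If $f$ has image $g$, then $f(\ba,\bb)$ is $g$ times a fixed nonzero factor. For $\bb=\ba+\one_Q$ this factor is
$$\pm\prod(x_i-x_j),\qquad\text{over } i\in Q,\ j\notin Q\text{ with }\theta_j(\bb)<\theta_i(\bb).$$
\end{lemma}

\begin{proof}
The $W_\mu$-orbit of a pair of fixed points in $\cY_c$ is determined by the orbits of its two terms. So $O$ is empty or a single orbit. We have $\Hom(\cE_\ba,\Theta_c\cE_\bb)=\Hom(\pi_1^*\cE_\ba,\pi_2^*\cE_\bb)$. Restrict to the complement of the preimages of the two boundaries. There the space of morphisms is the cohomology of $\pi_2^{-1}O_\bb$ with support in $O$. It is free over $H^\bullet_{\cI_\mu}(O)$ on the Thom class. The restriction is surjective by (P2). By (P3), its kernel is spanned by maps which factor through an indecomposable even complex supported on one of the two preimages. Pushing this complex forward by $\pi_1$ or $\pi_2$ gives (a).

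The factor in (b) is, up to our normalization, the Euler class of the normal space of $O$ in $\pi_2^{-1}O_\bb$. Since $\ba,\bb$ are sorted, it can be computed with $\cI$-orbits. It is then the normal space at $L_\ba$ to a Schubert cell in the Grassmannian $\pi_2^{-1}(L_\bb)$, which has the stated weights.
\end{proof}

\subsection{Traces}
A \emph{chain} of type $\epsilon$ consists of even complexes $P_0,\dots,P_m=P_0$ and morphisms $f_t:P_{t-1}\to\Theta_{\epsilon_t}P_t$. For $m=0$ it is an endomorphism of $P_0$. A \emph{loop} is a sequence $\gamma(0),\dots,\gamma(m)=\gamma(0)$ in $\Z^n$ such that $\gamma(t)=\gamma(t-1)+\epsilon_t\one_{\{i_t\}}$ for some indices $i_t$. Let $f(\gamma)\in K$ be the trace of the composite of the components of the $f_t$ along $\gamma$. The \emph{trace} of the chain is
$$\sum_\gamma f(\gamma)\,y^{\gamma(0)}\,v_{i_1}^{\epsilon_1}\otimes\dots\otimes v_{i_m}^{\epsilon_m}\in K[y^{\pm1}]\otimes V^\epsilon,$$
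where $v_i^{-1}$ denotes the dual basis. It is $W_\mu$-invariant. Let $\cT_\mu(\epsilon)$ be the span of all traces.

The trace depends on $f_t,f_{t+1}$ only through their composite $P_{t-1}\to\Theta_{\epsilon_t}\Theta_{\epsilon_{t+1}}P_{t+1}$. Any such morphism arises, with $P_t=\Theta_{\epsilon_{t+1}}P_{t+1}$. So we may compose chains with natural transformations. By (N1), (N2) and (N4), the spaces $\cT_\mu(\epsilon)$ are stable under the $X_t$, under inserting identity tensors, and under permuting the factors. Rotating a chain applies $Y_1^{\epsilon_1}$ and a cyclic permutation to its trace. So they are also stable under the $Y_t^{\pm1}$.

\begin{lemma}\label{l:peak}
We have $\cT_\mu(\epsilon)=\cD_\mu(\epsilon)^\circ$.
\end{lemma}

\begin{proof}
Let $m=0$. The equivariant stalks are free over $S$, so traces lie in $S[y^{\pm1}]^{W_\mu}$. By (P2), the coefficient of $y^\ba$ in the trace of an endomorphism of $\cE_\ba$ can be any polynomial fixed by the stabilizer of $\ba$ in $W_\mu$. By triangularity all invariants are traces. The stability properties above now give $\cD_\mu(\epsilon)^\circ\subset\cT_\mu(\epsilon)$ for every $\epsilon$.

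For the converse, note that translating a chain by $\varpi^{-1}$ multiplies its trace by $\det Y$. So we may assume that each $P_t$ is supported on the lattices in $\Gr^+$ with a fixed value $k_t\geqslant0$ of $\dim L/L_0$. We use induction on $m$, and then on $\sum_{t=1}^mk_t$. After a rotation we have $(\epsilon_1,\epsilon_2)=(1,-1)$. Compose $P_0\to\Theta_1\Theta_{-1}P_2$ with the flip. This only permutes two factors of the trace. The resulting map $P_0\to\Theta_{-1}\Theta_1P_2$ is adjoint to a map
$$g:\Theta_1P_0\to\Theta_1P_2.$$
If $(L,L')\in\cY_1$ with $L'\in\Gr^+$ and $L\notin\Gr^+$, then $L'=L+L_0$. So over $\Gr\setminus\Gr^+$ the map $\pi_1$ is injective on $\pi_2^{-1}(\Gr^+)$. Hence, over this open set, $g$ comes from a morphism $\pi_2^*P_0\to\pi_2^*P_2$. That morphism extends to $\cY_1$ by (P2). By the projective bundle theorem, it is a polynomial in the Chern class (N1) with coefficients in $\Hom(P_0,P_2)$. The corresponding part of the trace is obtained from traces of chains of length $m-2$ by inserting an identity tensor and applying powers of $X_1$.

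The remaining part of $g$ vanishes outside $\Gr^+$. By (P3) it factors through an even complex $P_1'$ on $\Gr^+$. This gives a chain beginning with $P_0\to\Theta_{-1}P_1'$ and $P_1'\to\Theta_1P_2$, in which $k_1$ has decreased by $2$. Both parts are covered by the induction hypothesis.
\end{proof}

\begin{lemma}\label{l:free}
Let $W_\mu$ be trivial. The $S$-module $\cT(\epsilon)$ has a basis $\{b_\gamma\}$ indexed by loops, such that $b_\gamma$ is the trace of a chain with $P_t=\cE_{\gamma(t)}$ and $f(\gamma)\neq0$.
\end{lemma}

\begin{proof}
The case $m=0$ was seen above. Otherwise define $b_\gamma$ by choosing each $f_t$ with image $1$ in Lemma \ref{l:edge}. It involves $\gamma$, and it involves only loops $\gamma'$ with $\gamma'(t)\leqslant\gamma(t)$ for all $t$. So the $b_\gamma$ are independent. By additivity, $\cT(\epsilon)$ is spanned by traces of chains of indecomposable complexes. By Lemma \ref{l:edge}(a), such a trace is a multiple of some $b_\gamma$ plus traces of chains with a smaller sum of dimensions of supports. So the $b_\gamma$ span.
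\end{proof}

\subsection{Proof of Theorem \ref{t:fft}}\label{ss:proof}
The quotient $\cP_\mu(V^\epsilon)/\cD_\mu(\epsilon)$ is a finite $\kk[x,y]^W$-module, whose support is stable under $Y\mapsto Y+c$. So we may invert $\det Y$. If $W_\mu$ is trivial, then $\cD(\epsilon)^\circ$ is free over $S$ by Lemmas \ref{l:peak} and \ref{l:free}. Hence it is the intersection of its localizations at the primes of height one, and Lemma \ref{l:codim1} gives the theorem.

In general, let $F\in\cP_\mu(V^\epsilon)^\circ$. Let $O_\ba$, with $\ba$ sorted, be maximal among the orbits of the $L_\bb$ such that $y^\bb$ occurs in $F$. Let $F_\ba$ be the coefficient of $y^\ba$, and let $W'$ be the stabilizer of $\ba$ in $W_\mu$. Let $N'$ be the set of coefficients of $y^\ba$ in traces of $\cI_\mu$-equivariant morphisms $\cE_\ba\to\Theta_{\epsilon_1}\cdots\Theta_{\epsilon_m}\cE_\ba$. It consists of $W'$-invariants, and it is an $S^{W'}$-module by (P2).

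Expand $F$ in the basis $\{b_\gamma\}$. By triangularity no loop with $\gamma(0)>\ba$ occurs. The indecomposable $\cI$-equivariant complex attached to $\ba$ is a summand of $\cE_\ba$. Moreover, by the Leray--Hirsch theorem, $\cI$-equivariant morphisms are $S$-combinations of $\cI_\mu$-equivariant ones. Hence $F_\ba\in SN'$. Write $F_\ba=\sum_js_jn_j$, where $n_j\in N'$ and $s_1=1,s_2,\dots$ is a basis of $S$ over $S^{W'}$. By Galois descent an expansion with $W'$-invariant coefficients is unique, so $F_\ba=n_1\in N'$.

Subtracting a trace from $F$, we therefore remove all the exponents in $W_\mu\ba$, and we add only exponents from the boundary of $O_\ba$. By induction $F\in\cT_\mu(\epsilon)=\cD_\mu(\epsilon)^\circ$. \qed

\section{The fibers at nilpotent elements}\label{s:fib}

The goal of this section is the following theorem.

\begin{theorem}\label{t:bound}
Let $e\in\g$ be nilpotent, with column lengths $m_1,\dots,m_s$. Then $\dim\cF_\mu(e)$ is at most the coefficient of $t^\mu$ in $\prod_jP_{m_j}(t_0,\dots,t_{\ell-1})$. Equality holds for $e=0$.
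\end{theorem}

\subsection{A triangular basis}
To $\ba\in\mathbb N^n$ and $u\in S_n$ we attach the bijection $w:\Z\to\Z$ such that
$$w(t)=na_{u(t)}+u(t)\quad(1\leqslant t\leqslant n),\qquad w(t+n)=w(t)+n.$$
Let $\inv(w)$ be its length in the extended affine symmetric group. For $F\in\cN$, let $F(w)\in S$ be the coefficient of $y^\ba\,v_{u(1)}\otimes\dots\otimes v_{u(n)}$. Permuting the tensor factors permutes the entries $w(1),\dots,w(n)$. Set
$$\kappa_w=\prod(x_i-x_j),\qquad\text{over } i<j\text{ such that }w^{-1}\text{ is increasing on }\{i,j\}+n\Z.$$
Set $d_t=\ell a_{u(t)}+j$ if $u(t)\in J_j$. This identifies the cosets $W_\mu w$ with the sequences $d\in\mathbb N^n$ of \emph{content} $\mu$, that is, with $\mu_j$ entries congruent to $j$ modulo $\ell$. Let $w_d$ be the longest element of the coset. It is characterized by the property that $w_d^{-1}$ is decreasing on each $J_j$. We abbreviate $\kk[X_\bullet]=\kk[X_1,\dots,X_n]$.

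\begin{lemma}\label{l:basis}
{\rm(a)} For each $d$ there is an element $b_d\in\cN$ such that $b_d(w_d)=\kappa_{w_d}$, and $b_d(v)=0$ unless $v\leqslant w_d$ in the Bruhat order.

{\rm(b)} Let $d_t\geqslant d_{t+1}$ and $f\in\kk[X_\bullet]$. If $d_t=d_{t+1}$, assume that $f$ is symmetric in $X_t,X_{t+1}$. Then some element of $\cN$ is alternating in the factors $t,t+1$, is supported on $\{v\leqslant w_d\}$, and agrees with $fb_d$ at $w_d$.

{\rm(c)} The elements of $\cN$ supported in lengths $<r$ form the module $\cN_{<r}=\sum_{\inv(w_d)<r}\kk[X_\bullet]\,b_d$.
\end{lemma}

\begin{proof}
Let $w=w_d$ and $\gamma(t)=\ba+\one_{\{u(1),\dots,u(t)\}}$. Each $\gamma(t)$ is sorted. Choose maps $\cE_{\gamma(t-1)}\to\Theta_1\cE_{\gamma(t)}$ with image $1$ in Lemma \ref{l:edge}. Close the chain by the map (N3)
$$\cE_{\gamma(n)}=\Theta_{-n}\cE_{\gamma(0)}\to\Theta_{-1}^n\cE_{\gamma(0)}.$$
After normalization this map is $\pm\Delta^{-1}$ times the inclusion $\det^{-1}\subset(V^*)^{\otimes n}$. By Lemma \ref{l:peak} the trace is an element $b\in\cN^\circ$. It lies in $\cN$ by \eqref{hartogs}, because $\Gr^+$ is closed.

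If $b(v)\neq0$, each vertex of the path attached to $v$ is $\leqslant$ the corresponding $\gamma(t)$. So $v\leqslant w$ by Deodhar's criterion \cite[Theorem 2.6.1]{BB}. Consider a pair $\{i,j\}$ in Lemma \ref{l:edge}(b). The step in direction $i$ contributes $x_i-x_j$ if $\theta_i>\theta_j$ after this step, and likewise for $j$. At least one of the two steps contributes. Both do exactly when $w^{-1}$ is increasing on $\{i,j\}+n\Z$. Hence $b(w)=\pm\kappa_w$, proving (a).

In (b) we have $w(t)>w(t+1)$. Replace the steps $t$ and $t+1$ by a composite
$$\cE_{\gamma(t-1)}\to\Theta_2\cE_{\gamma(t+1)}\to\Theta_1^2\cE_{\gamma(t+1)}.$$
By (N3) the trace is alternating. Deodhar's criterion still applies, since $w$ is the longer element in its coset modulo the transposition $(t,t+1)$. By Lemma \ref{l:edge}(b) and (N3), the value at $w$ is $\pm g\kappa_w$, where $g$ is any invariant of the stabilizer of $(\gamma(t-1),\gamma(t+1))$ in $W_\mu$. This stabilizer preserves $\{u(t),u(t+1)\}$, and it fixes both elements unless $d_t=d_{t+1}$. The other variables are supplied by the operators $X_s$ with $s\neq t,t+1$.

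For (c), let $w$ have maximal length in the support of $F$. Since $F$ is $W_\mu$-invariant, we have $w=w_d$ for some $d$. Fix $i<j$, and let $\Gamma$ be the infinite dihedral group generated by the reflections which exchange the residues $i$ and $j$. Setting $y_i=y_j$ in \eqref{rank1}, with $r=1$, gives
$$\sum_{v\in\Gamma w}F(v)\equiv0\mod(x_i-x_j).$$
If $w^{-1}$ is increasing on $\{i,j\}+n\Z$, then $w$ is the unique shortest element of $\Gamma w$, so $x_i-x_j$ divides $F(w)$. Thus $\kappa_w$ divides $F(w)$. We subtract a multiple of $b_d$ and repeat.
\end{proof}

\subsection{The relations}
Let $\lambda_1\leqslant\dots\leqslant\lambda_r$ be the sizes of the Jordan blocks of $e$. Cut $[1,n]$ into consecutive intervals $I_1,\dots,I_r$ of these sizes. Write $V^*=\bigoplus_k\kk[e]\,\xi_k$, where the $k$-th summand has dimension $\lambda_k$. Evaluating a covariant at $(e,0)$ and applying $\xi=\xi_1^{\otimes\lambda_1}\otimes\dots\otimes\xi_r^{\otimes\lambda_r}$ gives a linear map
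$$\Phi:\cN\to\cF_\mu(e).$$
For a set $I$ of positions, write $q_I=\prod_{t\in I}(z-X_t)$, a polynomial in a variable $z$.

\begin{lemma}\label{l:rel}
The map $\Phi$ is surjective. It kills the following elements, where $F\in\cN$.

{\rm(a)} The elements $Y_tF$.

{\rm(b)} The elements which are alternating in two positions of the same interval $I_k$.

{\rm(c)} The coefficients of $(q_{I_k}-z^{\lambda_k})F$.

{\rm(d)} The elements $\sum_\sigma\phi\cdot\sigma(F)$, defined as follows. Let $\mathsf B$ be a final segment of $I_{k-1}$, let $\mathsf A$ be an initial segment of $I_k$, and set $\mathsf C=I_k\setminus\mathsf A$. The polynomial $\phi$ is any coefficient of the remainder of $q_{\mathsf C}$ modulo $q_{\mathsf B}$. The sum is over the shortest representatives of the cosets $(S_{\mathsf B}\times S_{\mathsf A})\sigma$ in $S_{\mathsf B\sqcup\mathsf A}$.
\end{lemma}

\begin{proof}
Parts (a) and (b) are clear. Let $H_k=(\kk[z]/z^{\lambda_k})^*$. These are nested $\kk[z]$-submodules of $\kk[z]^*$. The value of $\xi$ on a monomial in the $X_t$ applied to $\Omega$ is a determinant of vectors $e^j\xi_k$. So the linear form $f\mapsto\xi(f\Omega)$ on $\kk[X_\bullet]=\kk[z]^{\otimes n}$ is
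$$\omega=\omega_1\otimes\dots\otimes\omega_r,$$
where $\omega_k$ spans the line $\Lambda^{\lambda_k}H_k\subset H_k^{\otimes\lambda_k}$. For $g\in\kk[x,y]^{W_\mu}$ we have $\Phi(gf\Omega)=\omega(f)\,g$. Thus $\Phi$ is surjective by Corollary \ref{c:gen}(a). By Corollary \ref{c:gen}(b) and part (a), it is enough to check (c) and (d) for $F=f\Omega$. Part (c) holds because $q_{I_k}$ acts on $\omega_k$ by the characteristic polynomial of a nilpotent operator.

For (d), put $H=H_k\supset H_{k-1}$. We must show that $\sum_\sigma\sgn(\sigma)\sigma^{-1}(\phi\,\omega)=0$. This alternating sum is the wedge product of the factors in $\mathsf B$ with those in $\mathsf A$. So it is enough to prove that, for $\beta\in\Lambda^{|\mathsf B|}H$, the element
$$\phi\cdot(\beta\otimes\omega_k)\in\Lambda^{|\mathsf B|}H\otimes\Lambda^{|\mathsf A|}H\otimes\Lambda^{|\mathsf C|}H$$
is killed by wedging the first two factors. This statement makes sense when $z$ is replaced by any endomorphism of $H$, and it is a polynomial identity in that endomorphism. So we may assume that there is an eigenbasis $(h_i)$ and that $\beta=h_Q$ is a wedge of eigenvectors. We have $\omega_k=\sum\pm h_{\bar Q'}\otimes h_{Q'}$, over the sets $Q'$ of size $|\mathsf C|$, with complements $\bar Q'$. If $Q\not\subset Q'$, then $h_Q\wedge h_{\bar Q'}=0$. If $Q\subset Q'$, the remainder vanishes at the corresponding eigenvalues.
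\end{proof}

\subsection{The upper bound}
Let $\cJ_d$ be the space of all $f\in\kk[X_\bullet]$ such that $\Phi(fb_d)\in\Phi(\cN_{<\inv(w_d)})$. By Lemma \ref{l:basis}(c) we have
\begin{equation}\label{sum}
\dim\cF_\mu(e)\leqslant\sum_d\dim\kk[X_\bullet]/\cJ_d.
\end{equation}

\emph{Step 1.} Assume that $d_n\geqslant\ell$. Then $L_{\gamma(n-1)}\supset\varpi^{-1}L_0$, which is a closed condition. So $v(n)>n$ for all $v\leqslant w_d$. By \eqref{hartogs} we get $b_d\in Y_n\cN$, and $d$ contributes nothing to \eqref{sum}. By Lemmas \ref{l:basis}(b) and \ref{l:rel}(b), the same holds if $d_t>d_{t+1}$ for two positions in one interval $I_k$. From now on we assume that $d_n<\ell$ and that $d$ is weakly increasing on each $I_k$.

Let $W_d$ be generated by the transpositions $(t,t+1)$ inside an interval $I_k$ with $d_t=d_{t+1}$. By the same two lemmas, $\cJ_d$ contains the polynomials fixed by any one of these transpositions. The Schubert polynomials form a basis of $\kk[X_\bullet]$ over $\kk[X_\bullet]^{W_d}$, and each of them except the top one is fixed by such a transposition. Hence the quotient of $\kk[X_\bullet]$ by the span of these polynomials is a cyclic $\kk[X_\bullet]^{W_d}$-module.

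\emph{Step 2.} For $\tau\in\Z$, let $q_{k,\tau}$ be the product of the $z-X_t$ with $t\in I_k$ and $d_t\geqslant\tau$. Set $q_{0,\tau}=1$. The coefficients of these polynomials generate $\kk[X_\bullet]^{W_d}$. We claim that $\cJ_d$ contains the ideal of $\kk[X_\bullet]$ defined by the relations
\begin{equation}\label{div}
q_{k,0}=z^{\lambda_k},\qquad q_{k-1,\,\tau+\ell-1}\ \text{ divides }\ q_{k,\tau}.
\end{equation}
The first relation is Lemma \ref{l:rel}(c). For the second, take
$$\mathsf B=\{t\in I_{k-1}\,;\,d_t\geqslant\tau+\ell-1\},\qquad\mathsf A=\{t\in I_k\,;\,d_t<\tau\}.$$
Let $w=w_d$. For $s\in\mathsf B$ and $t\in\mathsf A$ we have $d_s\geqslant d_t+\ell$. This implies $w(s)>w(t+n)$. In the case of equality, we use here that $w^{-1}$ is decreasing on the $J_j$ and that $s<t+n$.

Let $w'$ be obtained from $w$ by moving the entries in positions $\mathsf A$ in front of those in positions $\mathsf B$. Two entries change their order only if they differ by more than $n$, and their residues then still form an inversion of $w'$. Therefore
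$$w'=w_{d'}\ \text{ for some }d',\qquad\kappa_{w'}=\kappa_w,\qquad\inv(w)=\inv(w')+|\mathsf A||\mathsf B|.$$
Apply Lemma \ref{l:rel}(d) to $F=f'b_{d'}$. The longest representative $\sigma_0$ has length $|\mathsf A||\mathsf B|$ and moves $w'$ to $w$. All other terms are supported in smaller lengths. So the element in Lemma \ref{l:rel}(d) is congruent to $\phi\,\sigma_0(f')\,b_d$ modulo $\cN_{<\inv(w)}$. Since $f'$ is arbitrary, the claim follows.

\emph{Step 3.} By Steps 1 and 2, the term of \eqref{sum} indexed by $d$ is at most the dimension of the quotient of $\kk[X_\bullet]^{W_d}$ by \eqref{div}. In this quotient, adjoin the coefficients of the $q_{k,\tau}$ with $\tau\geqslant1$, one polynomial at a time. Order them by increasing $\tau+k(\ell-1)$, and then by increasing $k$. At each stage we have
$$q_{k-1,\,\tau+\ell-1}\ \mid\ q_{k,\tau}\ \mid\ q_{k,\tau-1},$$
and the outer terms have already been adjoined. The algebra classifying monic factors of degree $b$ of a monic polynomial of degree $a$ is free of rank $\binom ab$. So the dimension is at most
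$$\prod_{k}\prod_{\tau\geqslant1}\binom{\deg q_{k,\tau-1}-\deg q_{k-1,\tau+\ell-1}}{\deg q_{k,\tau}-\deg q_{k-1,\tau+\ell-1}},$$
which is read as zero if the degrees are incompatible with \eqref{div}. The same product counts the families of sets $Q_{k,\tau}$ such that
$$|Q_{k,\tau}|=\deg q_{k,\tau},\qquad Q_{k,0}=[1,\lambda_k],\qquad Q_{k-1,\tau+\ell-1}\subset Q_{k,\tau}\subset Q_{k,\tau-1}.$$
Write $Q_{k,\tau}=\{j\,;\,D(j,k)\geqslant\tau\}$. For fixed $j$, the numbers $D(j,k)$ are defined for the $m_j$ indices $k$ with $\lambda_k\geqslant j$. Call $(D_1,\dots,D_m)\in\mathbb N^m$ a \emph{parking sequence} if $D_{t+1}>D_t-\ell$ for all $t$ and $D_m<\ell$. Our conditions say exactly that each sequence $D(j,\cdot)$ is a parking sequence. The array $D$ determines $d$. So $\dim\cF_\mu(e)$ is at most the number of tuples of parking sequences of lengths $m_1,\dots,m_s$ and total content $\mu$.

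\emph{Step 4.} It remains to see that the parking sequences of length $m$, counted by content, have generating function $P_m$. Extend such a sequence by $D_{t+m}=D_t+\ell$. The inequality $D_{t+1}>D_t-\ell$ then holds for all $t\in\Z$. Conversely, a sequence with these two properties has exactly one shift which is a parking sequence, namely the one whose last negative term is $D_0$.

The numbers $D_t+\ell t$ increase strictly. They define an $m$-element subset of $\Z/(m+1)\ell$, with the same content as $D$. Shifting $D$ translates this subset by $\ell$. Shifting $m+1$ times advances its enumeration by one step. So parking sequences correspond to $m$-element subsets modulo translation by $\ell$. These translations act freely, since $m$ and $m+1$ are coprime. This gives $P_m$, and proves the inequality in Theorem \ref{t:bound}.

\subsection{The fiber at the origin}
First let $\kk=\mathbb C$, and let $\mathfrak m\subset\mathbb C[\cC]$ be the ideal of the origin. By Corollary \ref{c:gen}(a) and complete reducibility, we have $(\mathfrak m\cR)^G=\mathfrak m^G\,\mathbb C[x,y]$. Hence $\cF(0)$ surjects $W$-equivariantly onto the diagonal coinvariant ring $\mathbb C[x,y]/(\mathbb C[x,y]^W_+)$. By \cite{H2}, this ring is the tensor product of the sign representation and the permutation representation on $(\Z/(n+1))^n/(\Z/(n+1))$. Taking $W_\mu$-invariants gives
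\begin{equation}\label{lower}
\dim\cF_\mu(0)\geqslant\frac1{n+1}\prod_j\binom{n+1}{\mu_j}.
\end{equation}

Now let $\kk$ have characteristic $p$. Define $\cR_\Z\subset\Z[G/T\times\ft^2]$ in the same way as $\cR$. It is normal and finite over $\Z[\g^2]$. Suppose that $f\in\cR_\Z$ is divisible by $p$ in $\Z[G/T\times\ft^2]$. Then $f/p$ is regular outside the locus $p=\delta=0$. This locus has codimension two, because $\cC$ is irreducible in characteristic $p$. So $f/p\in\cR_\Z$. Therefore the map $\cR_\Z^{W_\mu}\otimes\kk\to\cR_\mu$ is injective. It is surjective by Corollary \ref{c:gen}(a). Thus the spaces $\cF_\mu(0)$ over $\kk$ and over $\mathbb C$ are obtained by base change from one finitely generated abelian group. So \eqref{lower} holds over $\kk$, and Theorem \ref{t:bound} is proved. \qed

\section{Center and commuting matrices}

From now on $\kk$ has characteristic $p$, and $\ell=p$. We refer to \cite{FP,J2} for the standard facts on $U$ used below. For $GL_n$ they hold for every $p$.

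\subsection{Twisted traces}
Let $\Fr:G\to G'$ be the Frobenius map, where $G'$ is a second copy of $GL_n$. We identify the $p$-center $Z_p\subset U$ with $\kk[\g]$, on which $G$ acts through $G'$. The algebra $U_\chi$ is the fiber of $U$ at the matrix $X=\Fr(\chi)$. The results of \S\S\ref{s:gr}--\ref{s:fib} will be applied to $G'$.

We have $U^G=\kk[h]^W$, where $h$ is the highest weight shifted by $\rho=(n-1,\dots,0)$. The subring $Z_p^G=S^W$ is given by $x_i=h_i^p-h_i$. A hat will denote base change from $S^W$ to its completion at $0$. Then $\hat U=\prod_\mu\hat U^\mu$.

Let $D$ be the factor on which $h\equiv0$. Its fiber at $X=0$ is the endomorphism algebra of the Steinberg module. Every nonempty closed $G$-stable subset of $\operatorname{Spec}\hat Z_p$ contains the origin. Hence $D$ is an Azumaya algebra over $\hat Z_p$. The same holds for each of the $p$ factors on which $h$ is congruent to a scalar.

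Let $M$ be a finite dimensional $G$-module whose tensor product with the Steinberg module is a projective generator for $U_0$. The bimodule $P=M\otimes D$ is projective over $\hat U\otimes_{\hat Z_p}D^{\rm op}$. It is a generator, since this holds at the origin. Let $A$ be its endomorphism algebra. The differential of the $G$-action on $P$ is the adjoint action, so $G$ acts on $A$ through $G'$.

For a $G$-equivariant $Z_p$-algebra $C$, we define $\Tr_G(C)$ to be the quotient of $C\otimes\kk[G]$ by the twisted commutators $cm-m\,g(c)$. Here $c\in C$, $m\in C\otimes\kk[G]$, and $g$ is the universal point of $G$. This construction is invariant under equivariant Morita equivalence. Passing to the opposite algebra only replaces $g$ by $g^{-1}$. By the Skolem--Noether theorem, tensoring $C$ with an equivariant Azumaya algebra tensors $\Tr_G(C)$ with an invertible module. We have
$$\Tr_G(Z_p)=\kk[\cC]^\circ\otimes_{\kk[G']}\kk[G],$$
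which is locally free of rank $p^{n^2}$ over $\kk[\cC]^\circ$. Set $\mathcal H=\Tr_{G'}(A)$. This is a module over $\hat\kk[\cC]^\circ$, and it is unchanged if $M$ is enlarged. The remarks above give the following facts.
\begin{itemize}
\item[(T1)] The module $\mathcal H\otimes_{\kk[G']}\kk[G]$ is locally isomorphic to $\Tr_G(\hat U)$, up to inversion on $G$.
\item[(T2)] The module $\Tr_G(\hat U)$ has a direct summand which is locally free of rank $p^{n^2+1}$ over $\hat\kk[\cC]^\circ$.
\item[(T3)] For nilpotent $\chi$, the fiber of $\mathcal H$ at $(\Fr(\chi),1)$ is $U_\chi/[U_\chi,U_\chi]$.
\end{itemize}

\subsection{Absence of torsion}

\begin{proposition}\label{p:tors}
The element $\delta$ is not a zero divisor on $\mathcal H$.
\end{proposition}

\begin{proof}
Let $\mathbb D$ be the Weyl algebra of the vector space $\g$, and set $\cL=\mathbb D/\mathbb D\operatorname{ad}(\g)$. On the open set $G\subset\g$, the algebra $\mathbb D$ is $\kk[G]\otimes U$, with center $\kk[G']\otimes Z_p$, and $\cL$ is $\Tr_G(U)$ up to inversion on $G$. We view $\cL$ as a module over the center of $\mathbb D$. It is supported on $\cC$. Let $\cL_0\subset\cL$ be the largest submodule whose support has dimension $<n^2+n$. By (T1) it is enough to prove that $\cL_0=0$.

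Let $N$ be the nilradical of $\kk[\cC]$. It is the largest submodule of $\kk[\cC]$ with support of dimension $<n^2+n$, and it is killed by a power of $\delta$. For the Bernstein filtration, $\operatorname{gr}\cL$ is a quotient of $\kk[\cC]$. It has full support by (T2). So $\operatorname{gr}\cL_0$ is a subquotient of $N$, and it is enough to know that $\cC$ is reduced. This is part of a theorem of Sempliner and Yang \cite{SY}. Here is a short proof in the present setting.

Suppose that $N\neq0$ has dimension $d$ and multiplicity $m$. Over the center of $\mathbb D$, the module $\cL_0$ has dimension $\leqslant d$, and its multiplicity in dimension $d$ is at most $p^dm$. Each component of the support of $N$ is stable under scaling $X$ and translating $Y$. So it contains a point $(0,Y)$ with $Y$ invertible, and it survives the flat base change in (T2). By (T2), the length of $\cL_0$ along this component is at least $p^{n^2+1}$ times that of $N$. Hence $d\geqslant n^2+1$.

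On the other hand, suppose that $X$ or $Y$ has two distinct eigenvalues. Then $\cC$ is locally at $(X,Y)$, in the smooth topology, the commuting scheme of a proper Levi subalgebra. By induction on $n$ it is reduced there. It is also reduced where $X$ is regular. So on the support of $N$ both matrices have a single eigenvalue, and $X$ has $r\geqslant2$ Jordan blocks. The nilpotent elements have codimension $r$ in the centralizer of $X$. Hence $d\leqslant n^2-r+2\leqslant n^2$, a contradiction.
\end{proof}

\subsection{The trace map}

\begin{theorem}\label{t:iso}
There is a $G'$-equivariant isomorphism of $\hat\kk[\cC]^\circ$-modules $\mathcal H\simeq\bigoplus_\mu\hat\cR_\mu^\circ$, which is compatible with the block decomposition.
\end{theorem}

\begin{proof}
\emph{Step 1: the map.} Restrict to $X\in\fb$, where the $p$-character vanishes on $\fn$. There $\cZ=D/D\fn$ is the baby Verma module with parameter $h$ near $0$. Its fibers are projective, hence free over the restricted enveloping algebra of $\fn$. So
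$$\cW=(M\otimes\cZ)/\fn(M\otimes\cZ)$$
is a $B$-equivariant vector bundle with an action of $A$. For $X\in\ft$, the module $\cZ$ is generated by a lowest weight vector, which identifies $\cW$ with $M\otimes\hat S$. We twist the $B$-action by a character so that this identification is $T$-equivariant. The Lie algebra $\fn$ acts trivially on $\cW$. Decomposing under $\ft$, we get
$$\cW=\bigoplus_{\lambda\in[0,p-1]^n}\cW_\lambda\otimes\kk_\lambda,$$
where $B$ acts on $\cW_\lambda$ through its Frobenius image $B'$. The algebra $A$ acts on $\cW_\lambda$ through the block given by the content of $\lambda$.

For $a\in A$, consider the function
$$(g,X,Y)\mapsto\tr\big(g^{-1}(a)\,Y\,;\,\cW_{\lambda,X}\big)$$
on $G'\times_{B'}\{(X,Y)\in\fb\times B'\,;\,XY=YX\}$. This scheme is proper over $\cC^\circ$. So the pull-back of the function to $G'/T'\times\ft\times T'$ lies in $\hat\cR^\circ$. We obtain an equivariant $\hat\kk[\cC]^\circ$-linear map
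$$\tau=(\tau_\lambda):\mathcal H\to\bigoplus_\lambda\hat\cR^\circ.$$

\emph{Step 2: injectivity and invariance.} For regular $x\in\ft$, the fiber of $U$ is semisimple, and its simple modules are the baby Verma modules. So over the regular part of $\ft$ we have $A=\prod_\lambda\End(\cW_\lambda)$, and the twisted traces on the $\cW_\lambda$ separate the elements of $\mathcal H$. By equivariance $\tau$ is injective after inverting $\delta$. By Proposition \ref{p:tors} it is injective.

For such $x$, the module $M\otimes\cZ$ is a direct sum of baby Verma modules, with multiplicity spaces $\cW_{\lambda,x}\otimes\kk_\lambda$. Hence, for $s\in T$,
\begin{equation}\label{char}
\tr(as\,;P_x)=\tr(s\,;D_x)\cdot\sum_\lambda s^\lambda\,\tau_\lambda(a)(x,\Fr(s)).
\end{equation}
The two traces in this formula do not depend on the choice of $B$. So $\tau$ takes values in the invariants of $W$, which acts on $\hat\cR^\circ$ and permutes the $\lambda$. These invariants are $\bigoplus_\mu\hat\cR^\circ_\mu$.

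\emph{Step 3: surjectivity.} By Corollary \ref{c:gen}(a), it is enough to obtain all $G'$-invariant elements. Through the sum in \eqref{char}, they form the ring $\hat S[s^{\pm1}]^W$, where $\hat S=\kk[[x]]=\kk[[h]]$. By flat base change it is enough to obtain $\kk[h,s^{\pm1}]^W$.

An element $f\in(U\otimes\End M)^G$ acts on $P$ by left multiplication and defines an element of $A^{G}$. Write it in a PBW basis with $\fn$ on the left, and apply it to the lowest weight vector. We see that $f$ acts on $\cW=M\otimes\hat S$ by a polynomial in $h$ of degree at most $\deg f$, whose part of degree $\deg f$ is $\bar f(h)$. Here $\bar f\in(\kk[\g]\otimes\End M)^G$ is the symbol of $f$. So $\tau(f)$ lies in $\kk[h,s^{\pm1}]^W$, and its part of degree $\deg f$ is $\tr(\bar f(h)s\,;M)$. Since $M$ may be enlarged, this applies to every $G$-module $M$.

Let $\nu$ be a dominant weight. Take for $M$ a tensor product of exterior powers $\Lambda^cV$ and a power of $\det$, with highest weight $\nu$. Then $\kk[\g]\otimes\End M$ has a good filtration, so every homogeneous $\bar f$ is a symbol. Take for $\bar f$ a product of invariant polynomials and of coefficients of the operators $\Lambda^c(1+zX)$ on the factors. On the highest weight line, the latter act by the elementary symmetric functions of $h_1,\dots,h_c$. So the coefficients of $s^\nu$ in the resulting traces span the invariants in $\kk[h]$ of the stabilizer of $\nu$. By induction on $\nu$ in the dominance order, the functions $\tr(\bar f(h)s\,;M)$ span $\kk[h,s^{\pm1}]^W$. By induction on the degree in $h$, so do the $\tau(f)$.
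\end{proof}

\subsection{Proof of the main theorems}
The coefficient of the top PBW monomial is a symmetrizing form on $U_\chi$, and it is invariant under the centralizer of $\chi$. So $Z(U_\chi)$ is dual to $U_\chi/[U_\chi,U_\chi]$. Let $\chi$ be nilpotent and let $e=\Fr(\chi)$. By (T3) and Theorem \ref{t:iso}, the space $Z(U_\chi^\mu)^*$ is the fiber of $\cR_\mu$ at $(e,1)$. Translating $Y$ identifies this fiber with $\cF_\mu(e)$. By Corollary \ref{c:gen}(a) it is spanned by images of $G'$-invariants. This proves Theorem A.

Set $c(m)=P_m(1,\dots,1)=\frac1{m+1}\binom{(m+1)p}{m}$. By Theorem A and Theorem \ref{t:bound}, we have
\begin{equation}\label{last}
\dim Z(U_0)=c(n),\qquad\dim Z(U_\chi)\leqslant\prod_ic(m_i)\quad\text{for nilpotent }\chi.
\end{equation}
For an arbitrary $\chi=\chi_s+\chi_n$, the algebra $U_\chi$ is Morita equivalent to $U_{\chi_n}(\mathfrak l)$, where $\mathfrak l$ is the centralizer of $\chi_s$. This is the Kac--Weisfeiler reduction, see \cite{FP,J2}. Since $\mathfrak l$ is a product of general linear Lie algebras, the first formula in \eqref{last} proves Theorem C for semisimple $\chi$.

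Now let $\chi$ be nilpotent and in Jordan form. Put the entries $z_1,\dots,z_{\lambda_k}$ on the diagonal of its $k$-th block. For distinct $z_j$ this matrix is semisimple, and its eigenvalue multiplicities are the column lengths of $\chi$. The dimension of the center is upper semicontinuous in the $p$-character. So the inequality in \eqref{last} is an equality. Hence the bound of Theorem \ref{t:bound} is attained for every $\mu$, which is Theorem B. The Kac--Weisfeiler reduction now gives Theorem C for all $\chi$. \qed

\end{document}
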